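\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Area}{Area}

\begin{document}
\title[Genus bounds for self-intersecting sweepouts]{Genus bounds for min-max with self-intersecting sweepouts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The self-intersections of an odd degree sweepout of a $3$-manifold $M$ can be removed at arbitrarily small cost in area. The cost in genus is at most the number of negative double points of a lift to $M\times\R$. Hence $M$ and $M\times\R$ have the same Simon-Smith width in every genus, and a non-Haken $M$ has the least Heegaard genus among all cross-sections of $M\times\R$. The genus bound comes from Khovanov homology.
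\end{abstract}
\maketitle

\section{Introduction}
A sweepout of a closed, connected, oriented Riemannian $3$-manifold $M$ is a one-parameter family of surfaces that appears from nothing, passes over $M$ and disappears again. There are two ways to extract from it a minimal surface of controlled genus. In the theory of Simon-Smith \cite{ss} the slices are embedded, and so is the minimal surface. In the mapping approach (\cite{cm}, \cite{z}, \cite{ri}) the slices are arbitrary maps. Such sweepouts are much easier to build, but they give only branched immersions. One would like to know when a sweepout by maps can be traded for an embedded one of the same area and genus.

To include neck-pinches and the birth and death of components, we parameterize the slices by the levels of a Morse function. A \emph{sweepout} is a triple $(N,u,f)$ where
\begin{enumerate}
\item $N$ is a closed oriented $3$-manifold,
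\item $u:N\to\R$ is a Morse function with distinct critical values,
\item $f:N\to M$ is a smooth map of odd degree.
\end{enumerate}
Write $\Sigma_t=u^{-1}(t)$ and $f_t=f|_{\Sigma_t}$. The \emph{area} of the sweepout is $\max_t\Area(f_t)$, counted with multiplicity. Its \emph{genus} is the largest genus $g(\Sigma_t)$ of a non-critical level, where the genera of the components are added.

The sweepout is \emph{embedded} if $(f,u):N\to M\times\R$ is an embedding. The slices then move through $M$ by isotopy, except for finitely many Morse singularities. A Heegaard foliation is an example. Let $W_g(M)$ be the infimum of the areas of the embedded sweepouts of genus at most $g$, with $\inf\emptyset=\infty$. The Simon-Smith theory, completed by Ketover's proof of the Pitts-Rubinstein genus bound, gives the following (see Section \ref{last} for this formulation).

\begin{thm}[\cite{ss}, \cite{cd}, \cite{dp}, \cite{k}]\label{SS}
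Suppose $M$ has an embedded sweepout of genus at most $g$ and area less than $A$. Then there are disjoint closed connected embedded minimal surfaces $\Gamma_i$ and positive integers $n_i$ with $0<W_g(M)\leq\sum n_i\Area(\Gamma_i)<A$ and
\begin{equation}\label{gb}
\sum_{\Gamma_i\text{ orientable}} n_i\,g(\Gamma_i)+\frac12\sum_{\Gamma_i\text{ non-orientable}} n_i\,(g(\Gamma_i)-1)\leq g.
\end{equation}
In the second sum $g(\Gamma_i)$ is the number of cross-caps.
\end{thm}

Embeddedness of the slices is a serious restriction. If two sheets are allowed to cross, one can cut and paste without changing the area, but all control of the genus is lost. For \emph{minimizing} problems this difficulty was overcome with tower arguments by Meeks-Yau \cite{my} and Freedman-Hass-Scott \cite{fhs}. For families of \emph{curves} on a surface it was overcome by Chambers-Liokumovich \cite{cl}. For families of surfaces some loss of genus is unavoidable (Example \ref{lens}). We bound the loss by a four-dimensional quantity.

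Choose a function $h:N\to\R$ and set $F_t=(f,h)|_{\Sigma_t}:\Sigma_t\to M\times\R$. After a small perturbation $(f,h)$ is \emph{generic} in the sense of Section \ref{basic}. For all but finitely many $t$, the map $F_t$ is then an immersion with finitely many transverse double points, and each of these has a sign. Let $\nu(t)$ be the number of negative ones. Our main result is:

\begin{thm}[Uncrossing Theorem]\label{main}
Let $(N,u,f)$ be a sweepout of $M$ of area less than $A$, and let $(f,h)$ be generic. Suppose that
\begin{equation}\label{hyp}
g(\Sigma_t)+\nu(t)\leq g
\end{equation}
for all but finitely many $t$. Then $M$ has an embedded sweepout of genus at most $g$ and area less than $A$. In particular, $M$ contains embedded minimal surfaces of total area less than $A$ that satisfy \eqref{gb}.
\end{thm}

\begin{rmk}
No bound is assumed on the number of double curves, triple points or cross-caps of $f_t$, or on the number of positive double points of $F_t$. Replacing $h$ by $-h$ exchanges the two signs.
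\end{rmk}

The first consequence concerns min-max among embedded surfaces of codimension two. Let $W_g(M\times\R)$ be the infimum of $\max_t\Area(F_t)$ in the product metric, taken over all sweepouts of genus at most $g$ and all $h$ such that $(f,h,u)$ is an embedding. These slices may be knotted, and their projections may cross freely. This freedom gains nothing:

\begin{thm}\label{width}
For every $M$ and every $g\geq0$ we have $W_g(M\times\R)=W_g(M)$.
\end{thm}

The second consequence is topological. Write $g(M)$ for the Heegaard genus. A classical question asks whether a degree one map $N\to M$ forces $g(N)\geq g(M)$ (see \cite{li}). Its case $N=\mathbb{S}^3$ is the Poincar\'e conjecture.

\begin{thm}\label{heegaard}
Let $M$ be irreducible and non-Haken. If a closed connected $3$-manifold $N$ is smoothly embedded in $M\times\R$ and separates the two ends, then $g(N)\geq g(M)$.
\end{thm}

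The proof does not use geometrization, even when $N=\mathbb{S}^3$.

These results fall short of identifying the two min-max theories. We do not know whether the Colding-Minicozzi width \cite{cm} of a Riemannian three-sphere always equals $W_0$. Theorem \ref{main} shows that it does if nearly optimal sweepouts by spheres can be lifted without negative double points.

The idea of the proof is to follow many smoothings of $f_t$ at once and count them modulo $2$. Around each singular point of $f_t$ the lift cuts out a link, and a cycle in the Khovanov complex of these links decides which smoothings are counted. The differential makes the count independent of $t$. The quantum filtration excludes all smoothings of genus greater than $g$.

Section \ref{two} explains the difficulty and states the key proposition. Section \ref{three} collects the tools, Section \ref{four} proves the proposition, and Section \ref{last} deduces the theorems. Appendix A contains a lemma on Heegaard genus.

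\section{Genus Bounds and Smoothing Lemma}\label{two}
A double curve of a surface in $M$ can be smoothed in two ways. The obvious choice is the one that respects orientations, and it does not work.

\begin{example}
Cover a graph of rank $k$ in a coordinate ball by small round balls in general position, whose union is a handlebody of genus $k$. Their boundaries form an immersed surface of genus zero. It lifts to an embedding in $M\times\R$, with one sphere at each height. But its oriented smoothing contains the boundary of the handlebody, which has genus $k$.
\end{example}

For curves, Chambers-Liokumovich \cite{cl} consider \emph{all} connected smoothings of each slice. They join these into a graph and find a path through it by the handshaking lemma. In this way they convert a homotopy between simple closed curves into an isotopy of unoriented curves with almost the same length bound. The literal analog for surfaces is false.

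\begin{example}\label{lens}
Project the standard sweepout of $\mathbb{S}^3$ to the lens space $M=L(3,1)$. The result has degree $3$ and genus $0$. By Lemma \ref{app}, $M$ has no embedded sweepout of genus $0$. So the term $\nu(t)$ cannot be dropped from \eqref{hyp}. A generic lift of this family to $M\times\R^3$ is embedded, so $\R$ cannot be replaced by $\R^3$ in Theorem \ref{width}.
\end{example}

Thus a parity argument for surfaces has to use the lift. We now state the one that we will prove.

Fix $g$ and $A$ as in Theorem \ref{main}. A \emph{region} is a compact $3$-dimensional submanifold of $M$, possibly $\emptyset$ or $M$. A \emph{path} is a family of regions with boundary of genus at most $g$, made of finitely many isotopies and Morse moves. The Morse moves are the pinching of a neck, the shrinking of a small sphere to a point, and their inverses. Let $\mathcal{P}$ be the set of regions with boundary of genus at most $g$ and area less than $A$, modulo paths along which the area stays less than $A$. Write $[\Omega]$ for the class of $\Omega$, and $\F[\mathcal{P}]$ for the $\F$-vector space with basis $\mathcal{P}$.

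Set $K_t=f(\Sigma_t)$. Let $\Omega_t$ be the closure of the set of points of $M\setminus K_t$ over which $f|_{\{u\leq t\}}$ has odd degree.

\begin{prop}[Smoothing Lemma]\label{key}
Under the hypotheses of Theorem \ref{main} there are elements $\Phi(t)\in\F[\mathcal{P}]$, defined for all but finitely many $t$, such that
\begin{enumerate}
\item $\Phi(t)=[\Omega_t]$ if $\Sigma_t$ is empty,
\item $\Phi(t)$ does not depend on $t$.
\end{enumerate}
\end{prop}

The algebra behind $\Phi$ is due to Khovanov \cite{kh}, Lee \cite{lee}, Bar-Natan \cite{bn} and Turner \cite{t}. Its use to bound genus goes back to Rasmussen \cite{ra}. Labelling small balls by Khovanov classes is the idea of the skein lasagna modules of Morrison-Walker-Wedrich \cite{mww}. Surfaces in $3$-manifolds modulo Bar-Natan's relations were studied by Asaeda-Frohman \cite{af}. For Khovanov maps of surfaces with double points, where the two signs also behave differently, see \cite{cckk} and \cite{isst}. The only theorem on link homology that we need is invariance under Reidemeister moves.

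\section{Collapsing and Link Homology}\label{three}
\subsection{Preliminary lemmas and notation}\label{basic}
A map from a surface to $M$ is \emph{stable} if its only singularities are transverse double curves, transverse triple points and cross-caps. We call $(f,h)$ \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] If $x\in\Sigma_t$ is a critical point of $u$, then $f$ is a local diffeomorphism at $x$, no other point of $\Sigma_t$ maps to $f(x)$, and $f_t$ is stable away from $x$.
\item[(G2)] For all but finitely many non-critical $t$ the map $f_t$ is stable. At each remaining non-critical time it has one further singularity, of codimension one. This is a tangency of two sheets, a tangency of a sheet with a double curve, a quadruple point, a sheet through a cross-cap, or the birth or death of two cross-caps.
\item[(G3)] Each $F_t$ identifies only finitely many pairs of points, and these pairs are disjoint. At each pair, $f_t$ has two transverse immersed sheets. For all but finitely many $t$, $F_t$ is an immersion with transverse double points, none of them over a triple point of $f_t$.
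\end{enumerate}
Conditions (G1) and (G2) hold after a $C^\infty$-small perturbation of $f$, by transversality and the classification of codimension one singularities (\cite{go}, \cite{ro}). Condition (G3) then holds for generic $h$, because equality of two heights is one equation. A non-critical time that is not among the exceptions in (G2) and (G3) is called \emph{regular}.

If a sphere $\partial B$ is in general position with respect to $f_t$, then $K_t\cap\partial B$ is a link diagram, with crossings determined by $h$. We orient $\partial B$ as the boundary of $B$, and the link as the boundary of $f_t^{-1}(B)$. We orient $M\times\R$ so that a positive double point produces a positive Hopf link. Call a link \emph{simple} if it is a split union of unknots and Hopf links.

\begin{lemma}\label{small}
Let $y\in K_t$ not be the image of a critical point in $\Sigma_t$. In suitable coordinates, every small round ball $B$ about $y$ has boundary transverse to $f_t$ and to its double curves. Moreover $f_t^{-1}(B)$ is a union of disks, and the link on $\partial B$ is simple.
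\end{lemma}
\begin{proof}
The transversality and the disks are read off from the normal forms. The non-immersive ones are the cross-cap $(a,b^2,ab)$ and the germs $(a,b^2,b^3\pm a^2b)$. In every case a single component of the link has at most two self-crossings, so it is unknotted. Components that come from preimages of $y$ at different heights are split from each other. By (G3), two components at the same height are embedded circles that cross twice. They form an unlink or a Hopf link.
\end{proof}

The next definition lets us ignore the area of anything that happens near a graph.

\begin{defn}
A \emph{collapse} of an open set $U\subset M$ at time $t$ is a smooth family $\rho_\tau:M\to M$, $\tau\in[0,1]$, such that $\rho_0=\mathrm{id}$, $\rho_\tau$ is a diffeomorphism for $\tau<1$, $d\rho_1$ has rank at most one on $U$, and $\Area(\rho_\tau\circ f_t)<A$ for all $\tau\in[0,1]$.
\end{defn}
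A collapse at time $t$ is also a collapse at all nearby times.

\begin{lemma}[Collapsing Lemma]\label{collapse}\
\begin{enumerate}
\item Let $Z\subset M$ be a compact set that is a $1$-dimensional submanifold outside a finite set $V$. For each $t$, some neighborhood of $Z$ has a collapse at time $t$.
\item Let $\rho$ be a collapse of $U$ at all times in a compact set $I$. Consider regions $\Omega$ with $g(\partial\Omega)\leq g$ and $\partial\Omega\subset K_t\cup U$ for some $t\in I$. For $\tau$ close to $1$ the class $[\Omega]_\rho:=[\rho_\tau(\Omega)]$ is defined and independent of $\tau$. It is constant along paths of such regions.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\zeta$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In normal coordinates about each point of $V$ set $\beta_\tau(x)=(1-\tau\zeta(|x|/r))x$. Let $\eta:Z\to[0,1]$ be smooth, equal to $0$ within distance $r/4$ of $V$ and to $1$ beyond distance $r/2$. In tubular coordinates $(s,y)$ about $Z\setminus V$ set
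\[
\alpha_\tau(s,y)=\big(s,\,(1-\tau\eta(s)\zeta(|y|/\delta))\,y\big),\qquad \delta\ll r.
\]
Put $\rho_\tau=\beta_\tau\circ\alpha_\tau$. Then $d\rho_1$ has rank at most one near $Z$. For $\delta$ small in terms of $r$, the maps $\rho_\tau$ have Lipschitz constant bounded independently of $r$ and $\delta$. They are the identity outside the $2r$-neighborhood of $Z\cup V$, and the area of $f_t$ in this neighborhood tends to $0$ with $r$.

(2) As $\tau\to1$, the area of $\rho_\tau(\partial\Omega)$ tends to
\[
\Area(\rho_1|_{\partial\Omega})\leq\max_{t\in I}\Area(\rho_1\circ f_t)<A.
\]
The convergence is uniform along a path. Apply $\rho_\tau$ to the whole path.
\end{proof}

\begin{lemma}[cf.\ Lemma C.1 in \cite{dp}]\label{disks}
Let $\Omega$ be a region and $B$ a ball with $\partial B$ transverse to $\partial\Omega$. By isotopies and Morse moves inside $B$ that do not increase the genus, one can make $\partial\Omega\cap B$ a union of disks. These disks are determined up to isotopy by their boundaries.
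\end{lemma}
\begin{proof}
Each circle of $\partial\Omega\cap\partial B$ bounds a disk in $\partial B$. Push these disks into $B$ and pinch along them, innermost first. This leaves disks and closed components. Compress the closed components to spheres by the loop theorem, and remove the spheres, innermost first. Uniqueness follows from Alexander's theorem.
\end{proof}

Finally, a function $\F^c\to\F$ is given by a unique polynomial of degree at most one in each variable. Its \emph{degree} is the total degree, with $\deg0=-\infty$. Linear substitutions do not raise the degree. Summing over one variable lowers it by at least one. Hence
\begin{equation}\label{cw}
\sum_{x\in\F^c}P(x)\neq0\quad\Longrightarrow\quad\deg P\geq c.
\end{equation}

\subsection{Theory of colorings}
Let $L$ be an oriented planar link diagram with $m$ components, $n_+$ positive crossings and $n_-$ negative crossings. A \emph{state} $s$ chooses the $0$- or the $1$-smoothing at each crossing. At a positive crossing the $0$-smoothing is the oriented one, and at a negative crossing it is the other one. Let $|s|$ be the number of $1$-smoothings and $k(s)$ the number of resulting circles.

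A \emph{coloring} $\kappa$ assigns an element of $\F$ to each edge of $L$. Let $C(L)$ be the $\F$-vector space spanned by the pairs $(s,\kappa)$ for which $\kappa$ is constant on each circle of $s$. An element $z$ of $C(L)$ is thus a collection of functions $z_s:\F^{k(s)}\to\F$. Define
\begin{equation}\label{d}
(dz)_s(\kappa)=\sum_c z_{s-c}(\kappa).
\end{equation}
Here $c$ runs over the crossings with $s(c)=1$ that are \emph{monochrome} for $\kappa$, meaning that their four edges have the same color. The state $s-c$ is $s$ with the smoothing at $c$ changed to $0$. The \emph{level} of $z$ is
\begin{equation}\label{level}
\ell(z)=\min_s\big(k(s)-2\deg z_s+|s|+n_+-2n_-\big).
\end{equation}
This is the Bar-Natan complex of the algebra $\F[X]/(X^2+X)$ with its quantum filtration, written in the basis of idempotents (\cite{bn}, \cite{t}).

Bar-Natan's invariance theorem (Theorem 1 and Section 9.3 in \cite{bn}) says that a Reidemeister move induces a chain homotopy equivalence whose maps and homotopies do not lower the level. These maps are sums of maps induced by cobordisms that are products outside the disk of the move.

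The complex is a direct sum over colorings. A nonzero summand is a tensor product of acyclic complexes
\begin{equation}\label{Y}
Y=(\F e_0\to\F e_1),
\end{equation}
one for each monochrome crossing. So the homology has a basis given by the \emph{proper} colorings, those in which both strands change color at every crossing. Each proper coloring is compatible with exactly one state.

Shade the plane as a checkerboard, with the unbounded region white. Let $\kappa_0$ be $1$ on the edges that have a shaded region on their right, and $0$ on the others. This coloring is proper, and its state is the oriented smoothing. The proper colorings are the $\kappa_0+x$ with $x\in\F^m$, where $x_i$ is added along the $i$th component. For a cycle $z$, let $\varphi_z(x)$ be the coefficient of $\kappa_0+x$ in $z$. Then $z\mapsto\varphi_z$ identifies the homology with the space of all functions $\F^m\to\F$.

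For an edge $a$ on the $i$th component, let $X_a$ be multiplication by $\kappa(a)$. It is a chain map, and
\begin{equation}\label{X}
\ell(X_az)\geq\ell(z)-2,\qquad \varphi_{X_az}=(\kappa_0(a)+x_i)\,\varphi_z.
\end{equation}

\begin{lemma}\label{link}
Let $L$ represent a simple link with $\nu$ negative Hopf pairs. Let $\Lambda\subset\F^m$ be the subspace on which $x_i=x_j$ for every Hopf pair $i,j$ of either sign.
\begin{enumerate}
\item If $z$ is a cycle with $\varphi_z=0$, then $z=dy$ for some $y$ with $\ell(y)\geq\ell(z)$.
\item Let $r$ be an integer and $\varphi$ a function supported in $\Lambda$. There is a cycle $z$ with $\varphi_z=\varphi$ and $\ell(z)\geq m-2\nu-2r$ if and only if $\deg(\varphi|_\Lambda)\leq r$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map of a Reidemeister move commutes with $X_a$ when the color is read at a point outside the disk of the move. There is such a point on each component, and $\kappa_0$ does not change there. By \eqref{X}, the common eigenspaces of these operators on homology are the lines spanned by the proper colorings. So the map preserves $\varphi_z$.

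We may therefore assume that $L$ is a disjoint union of crossingless circles and two-crossing Hopf diagrams. Then $C(L)$ is the tensor product of their complexes. A circle contributes $1$ and $X$, of levels $1$ and $-1$.

In a Hopf diagram the states $00$ and $11$ have two circles, with colors $X_1,X_2$. The states $10$ and $01$ have one circle, with color $X$. From $00$ to $10\oplus01$, and from there to $11$, the differential sends
\begin{gather*}
1\mapsto(1,1),\qquad X_1\mapsto(X,X),\\
(1,0)\mapsto1+X_1+X_2,\qquad (X,0)\mapsto X_1X_2.
\end{gather*}
Each arrow joins two elements of the same level. These eight elements extend to a basis adapted to the filtration by adding the cycles $X_1+X_2$ and $X_1(1+X_2)$ in state $00$, and the cycles $1$ and $X_1$ in state $11$.

For the positive Hopf link the first two of these cycles represent the indicator functions of $\Lambda$ and of a point of $\Lambda$. Their levels are $2$ and $0$. For the negative Hopf link the same is true of the last two cycles, and their levels are $0$ and $-2$. In each case the other two cycles represent functions that vanish on $\Lambda$.

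It follows that the filtered complex $C(L)$ is the direct sum of its homology and of acyclic two-term complexes, each concentrated in one level. This proves (1). The basis elements supported in $\Lambda$ are the monomials in a system of affine coordinates on $\Lambda$. A monomial of degree $r$ has level $m-2\nu-2r$. This proves (2).
\end{proof}

\section{Proof of Smoothing Lemma: Proposition \ref{key}}\label{four}
\subsection{Strategy}
We remove balls from $M$ so that only double arcs remain. A smoothing of the arcs determines a state of the link on the boundary of the balls. A cycle $z$ then gives the smoothing a weight, namely the sum of $z$ over all colorings of its components.

If $z$ has high level, it consists of polynomials of low degree. By \eqref{cw}, a smoothing of nonzero weight then has few components in comparison with its Euler characteristic, which is a genus bound. If $z$ is changed by a boundary, the weights change in pairs, and the two members of a pair differ by sliding a saddle along a double arc. This lets us absorb each singular event of the family into one ball, with no case analysis.

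\subsection{Set up}
Let $t$ be non-critical. A \emph{system} is a finite collection $\B$ of disjoint closed balls in $M$ with the following properties.
\begin{enumerate}
\item Outside the interiors of the balls, $F_t$ is injective and $f_t$ is an immersion whose only multiple points form finitely many transverse double \emph{arcs}. The boundary spheres are transverse to $f_t$ and to the arcs.
\item The preimage of the balls under $f_t$ is a union of disks, with at least one in each component of $\Sigma_t$.
\item The link on each boundary sphere is simple.
\end{enumerate}

Let $Z_t$ be the closure of the set of multiple points of $f_t$ in $M$. Take a finite set $V\subset K_t$ that contains all singularities of $f_t$ other than transverse double points, and the projections of all double points of $F_t$. Suppose also that $V$ meets every closed double curve and the image of every component of $\Sigma_t$. Call such a set \emph{sufficient}. By Lemma \ref{small}, the balls of small radius $r$ about its points form a system $\B_r(V)$.

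Fix a system with $m$ disks and $E$ arcs. A \emph{face} is a component of what remains of $K_t$ after the open balls and the arcs are removed. From each boundary sphere that meets $K_t$ delete a point outside $\Omega_t$, and place the resulting planar diagrams side by side. This gives a diagram $L$ of a simple link with $m$ components, whose shading comes from $\Omega_t$. The coloring $\kappa_0$ records whether the orientation of $\Sigma_t$ agrees with that of $\partial\Omega_t$. So it is the restriction of a coloring of the faces, which we also call $\kappa_0$.

Transport along an arc identifies the crossings at its two ends. It preserves the order of the heights, and it reverses the orientations of the sphere and of both strands. The two crossings therefore have opposite signs, and each smoothing of the arc is the $0$-smoothing at one end and the $1$-smoothing at the other. A choice $\sigma$ of smoothings for all the arcs thus induces a state $s(\sigma)$ with
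\begin{equation}\label{balance}
|s(\sigma)|=n_+=n_-=E.
\end{equation}

Let $R_\sigma$ be the smoothed surface outside the balls. It is glued from the faces along $2E$ intervals, just as $\Sigma_t$ minus the disks is. Hence
\begin{equation}\label{chi}
\chi(R_\sigma)=\chi(\Sigma_t)-m.
\end{equation}
Cap off $R_\sigma$ with disjoint disks in the balls. The result bounds a region $\Omega_\sigma$ that agrees with $\Omega_t$ outside the balls and thin tubes about the arcs. The \emph{weight} of $\sigma$ with respect to $z\in C(L)$ is
\begin{equation}\label{weight}
w_\sigma(z)=\sum_{\kappa:\,\pi_0(R_\sigma)\to\F}z_{s(\sigma)}(\kappa|_L).
\end{equation}

Let $G\subset\F^m$ be the subspace on which $x_i=x_j$ whenever the disks $i$ and $j$ lie in the same component of $\Sigma_t$. Set
\begin{equation}\label{Q}
Q=m-\chi(\Sigma_t)-2g.
\end{equation}

\begin{defn}
A cycle $z\in C(L)$ is \emph{good} if $\ell(z)\geq Q$, the function $\varphi_z$ is supported in $\Lambda$, and $\varphi_z|_G$ is the indicator function of $0$.
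\end{defn}

A \emph{collapse for $\B$} is a collapse at time $t$ of an open set $U$ that contains the balls and the arcs. We always take the tubes inside $U$. Given such a collapse $\rho$ and a good cycle $z$, define
\begin{equation}\label{Phi}
\Phi(t,\B,\rho)=\sum_\sigma w_\sigma(z)\,[\Omega_\sigma]_\rho.
\end{equation}

\subsection{Outline of Argument}
The proof has seven steps. In the first five, $t$ is a fixed regular time. Steps 3, 4 and 7 are completed in the subsections that follow.

\medskip\noindent\textbf{Step 1:} \emph{The system $\B_r(V)$ has a good cycle.} Its link has $\nu(t)$ negative Hopf pairs. Suppose $\Sigma_t$ has $c$ components, and choose disks $i_1,\dots,i_c$, one in each. Let $\varphi$ be $\prod_j(1+x_{i_j})$ on $\Lambda$ and $0$ elsewhere. By Lemma \ref{link}(2) and \eqref{hyp}, $\varphi$ is represented by a cycle of level at least
\[
m-2\nu(t)-2c=m-\chi(\Sigma_t)-2\big(g(\Sigma_t)+\nu(t)\big)\geq Q.
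\]

\medskip\noindent\textbf{Step 2:} \emph{If $\ell(z)\geq Q$ and $w_\sigma(z)\neq0$, then $g(\partial\Omega_\sigma)\leq g$.} Put $s=s(\sigma)$, and let $c$ be the number of components of $\partial\Omega_\sigma$. By \eqref{cw} we have $\deg z_s\geq c$. By \eqref{level} and \eqref{balance} we have $k(s)-2\deg z_s\geq Q$. So by \eqref{chi} and \eqref{Q},
\begin{equation}\label{count}
2c-2g(\partial\Omega_\sigma)=\chi(\Sigma_t)-m+k(s)\geq2\deg z_s-2g\geq2c-2g.
\end{equation}
Thus every term with nonzero weight in \eqref{Phi} is defined. By Lemma \ref{collapse}(2) it does not depend on the tubes or on the capping disks.

\medskip\noindent\textbf{Step 3:} \emph{The sum \eqref{Phi} does not depend on the good cycle.} See Section \ref{s3}.

\medskip\noindent\textbf{Step 4:} \emph{Suppose each ball of a system $\B'$ lies in the interior of a ball of a system $\B$, and let $\rho$ be a collapse for $\B$. If $\B'$ has a good cycle then so does $\B$, and $\Phi(t,\B',\rho)=\Phi(t,\B,\rho)$.} See Section \ref{s4}. The interiors of the balls of any system contain a sufficient set. So by Step 1, every system has a good cycle.

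\medskip\noindent\textbf{Step 5:} \emph{The element $\Phi(t):=\Phi(t,\B,\rho)$ does not depend on $\B$ or $\rho$.} Let $(\B^i,\rho^i)$, $i=1,2$, be two choices. Take sufficient sets $V_i$ in the interiors of the balls of $\B^i$, and put $V=V_1\cup V_2$. Let $\rho$ be a collapse of a neighborhood of $Z_t\cup V$. We claim that for small $r$,
\[
\Phi(t,\B^i,\rho^i)=\Phi(t,\B_r(V_i),\rho^i)=\Phi(t,\B_r(V_i),\rho)=\Phi(t,\B_{2r}(V),\rho).
\]
The outer equalities are Step 4. For the middle one, build $\Omega_\sigma$ with very thin tubes and with capping disks close to the boundary spheres. The number of disks is bounded independently of $r$, so $\Area(\partial\Omega_\sigma\setminus K_t)=O(r^2)$. For small $r$, the area of $\partial\Omega_\sigma$ therefore stays below $A$ throughout both collapses. Hence $[\Omega_\sigma]_{\rho^i}=[\Omega_\sigma]=[\Omega_\sigma]_\rho$ whenever $\sigma$ has nonzero weight.

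If $\Sigma_t$ is empty, we may take $\B=\emptyset$ and $z=1$. This gives (1) in Proposition \ref{key}.

\medskip\noindent\textbf{Step 6:} \emph{$\Phi$ is constant on the regular times near any non-critical time $t_0$.} Choose a sufficient set $V$ at time $t_0$, a collapse $\rho$ of a neighborhood $U$ of $Z_{t_0}\cup V$, and a system $\B=\B_r(V)$ inside $U$. For $t$ near $t_0$, $\B$ is still a system and $\rho$ is still a collapse for it. Outside the balls $K_t$ changes only by an isotopy. So the diagram, the good cycles and the weights do not change. The regions $\Omega_\sigma$ move by isotopies with $\partial\Omega_\sigma\subset K_t\cup U$. Now apply Lemma \ref{collapse}(2).

\medskip\noindent\textbf{Step 7:} \emph{The same holds near a critical value of $u$.} See Section \ref{s7}. Steps 6 and 7 give (2) in Proposition \ref{key}.

\subsection{Completion of Step 3: Sliding a saddle}\label{s3}
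We first show that
\begin{equation}\label{exact}
\sum_\sigma w_\sigma(dy)\,[\Omega_\sigma]_\rho=0\qquad\text{if }\ell(y)\geq Q.
\end{equation}
Suppose $\sigma$ and $\sigma'$ differ only on an arc $e$. Let $s$ be the state that has the $0$-smoothing at both ends of $e$ and agrees with $s(\sigma)$ elsewhere. Let $T$ be the surface that agrees with $R_\sigma$ away from $e$ and has one saddle in the tube about $e$, joining these two $0$-smoothings. The colorings of the components of $T$ are the colorings of $R_\sigma$ that give the four sheets along $e$ the same color. The same description holds with $\sigma'$ in place of $\sigma$. Put
\[
v(\sigma,\sigma')=\sum_{\kappa:\,\pi_0(T)\to\F}y_s(\kappa|_L).
\]
By \eqref{d} we have $w_\sigma(dy)=\sum_{\sigma'}v(\sigma,\sigma')$, where $\sigma'$ runs over the smoothings that differ from $\sigma$ on one arc. Since $v$ is symmetric, it is enough to show that $[\Omega_\sigma]_\rho$ and $[\Omega_{\sigma'}]_\rho$ are defined and equal whenever $v(\sigma,\sigma')\neq0$.

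In that case, let $\hat T$ be $T$ capped off with disks, and let $c$ be its number of components. By \eqref{cw}, $\deg y_s\geq c$. Since $|s|=E-1$, we have $k(s)-1-2\deg y_s\geq Q$. Therefore
\[
\chi(\hat T)=\chi(\Sigma_t)-m-1+k(s)\geq2c-2g,
\]
and so $g(\hat T)\leq g$. Slide the saddle along $e$ into the ball at one end and apply Lemma \ref{disks}. One end gives $\Omega_\sigma$ and the other gives $\Omega_{\sigma'}$. Both paths are supported in $U$, so Lemma \ref{collapse}(2) proves \eqref{exact}.

Now let $z$ and $z'$ be good, and put $\varphi=\varphi_{z+z'}$. Define the integer $r$ by $Q=m-2\nu-2r$, where $\nu$ is the number of negative Hopf pairs of $L$. The function $\varphi$ is supported in $\Lambda$ and vanishes on $G$. By Lemma \ref{link}(2), $\deg(\varphi|_\Lambda)\leq r$.

Call two disks \emph{neighbors} if their boundaries contain edges of a common face. Every face meets a disk. Two faces that are adjacent in $\Sigma_t$ along an arc meet a common disk at the end of the arc. So any two disks in the same component of $\Sigma_t$ are joined by a chain of neighbors. In other words, $G$ is cut out by the linear forms $x_i+x_j$ with $i,j$ neighbors. Take a maximal independent set of their restrictions to $\Lambda$ and extend it to a system of coordinates. In these coordinates we see that
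\[
\varphi=\sum_{i,j\text{ neighbors}}(x_i+x_j)\,\psi_{ij},
\]
where each $\psi_{ij}$ is supported in $\Lambda$ and has degree at most $r-1$ there.

By Lemma \ref{link}(2), $\psi_{ij}$ is represented by a cycle $y_{ij}$ of level at least $Q+2$. Choose edges $a$ and $b$ of the components $i$ and $j$ that lie in one face, and put $z_{ij}=(X_a+X_b)y_{ij}$. We have $\kappa_0(a)=\kappa_0(b)$. So by \eqref{X}, $z_{ij}$ has level at least $Q$ and represents $(x_i+x_j)\psi_{ij}$. All the weights of $z_{ij}$ vanish, because each coloring in \eqref{weight} is constant on faces. By Lemma \ref{link}(1),
\[
z+z'+\sum z_{ij}=dy\qquad\text{with }\ell(y)\geq Q.
\]
Step 3 now follows from \eqref{exact}.

\subsection{Completion of Step 4: Merging balls}\label{s4}
Objects that belong to $\B'$ carry a prime. Let $D$ be the union of the balls of $\B$ with the interiors of the balls of $\B'$ removed. A smoothing $\theta$ of the double arcs in $D$ gives a surface $R_\theta\subset D$. It also gives states $s'(\theta)$ of $L'$ and $s(\theta)$ of $L$. As in \eqref{chi}, $\chi(R_\theta)=m-m'$. Define $\Theta:C(L')\to C(L)$ by
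\begin{equation}\label{Theta}
(\Theta z)_s(\kappa)=\sum_{\theta:\,s(\theta)=s}\ \ \sum_{\substack{\tilde\kappa:\,\pi_0(R_\theta)\to\F\\ \tilde\kappa|_L=\kappa}}z_{s'(\theta)}(\tilde\kappa|_{L'}).
\end{equation}
We show that $\Theta$ takes good cycles to good cycles. An arc from $L'$ to $L$ has the same sign and the same type of smoothing at its two ends. An arc with both ends on $L'$, or both ends on $L$, has opposite signs and opposite types.

\medskip\noindent\emph{$\Theta$ is a chain map.} Split \eqref{Theta} according to the coloring of the faces in $D$. Each nonzero summand is a tensor product of maps, one for each monochrome arc. In the notation of \eqref{Y}, these maps are:
\begin{itemize}
\item the identity of $Y$, for an arc from $L'$ to $L$;
\item the map $Y\otimes Y\to\F$ that sends $e_i\otimes e_j$ to $1$ exactly when $i\neq j$, for an arc with both ends on $L'$;
\item the map $\F\to Y\otimes Y$ given by $1\mapsto e_0\otimes e_1+e_1\otimes e_0$, for an arc with both ends on $L$.
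\end{itemize}
All three are chain maps over $\F$.

\medskip\noindent\emph{$\Theta$ raises the level by at least $Q-Q'=m-m'$.} Fix $\theta$. The quantity $|s|+n_+-2n_-$ is the same for $s(\theta)$ and $s'(\theta)$, because an arc with both ends on one diagram contributes $1+1-2=0$ to it.

Consider a component of $R_\theta$ with $p$ boundary circles on $L'$ and $q$ on $L$. In \eqref{Theta} the colors of the $p$ circles are set equal to a single variable. If $q=0$ we sum over this variable. If $q\geq1$ we identify it with the color of one of the $q$ circles, and multiply by the polynomial of degree $q-1$ which says that all $q$ colors agree. In both cases the degree changes by at most $q-1$. So the total change in $k-2\deg$ is at least
\[
\sum\big(q-p-2(q-1)\big)=\sum(2-p-q)\geq\chi(R_\theta)=m-m',
\]
where the sums are over the components of $R_\theta$.

\medskip\noindent\emph{The effect of $\Theta$ on homology.} Let $\iota:\F^m\to\F^{m'}$ give each small disk the value of the large disk that contains it. The surface $f_t^{-1}(D)$ is a union of $m$ punctured disks. So the colorings of the faces in $D$ that are proper along every arc are exactly the $\kappa_0+x$ with $x\in\F^m$. A coloring that is proper on both $L'$ and $L$ is of this kind. Applying $\Theta$ to sums of proper colorings, we find
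\[
\varphi_{\Theta z}=\varphi_z\circ\iota.
\]
The map $\iota$ restricts to an isomorphism $G\to G'$.

Suppose two large disks bound a Hopf pair. Their linking number is their algebraic intersection number in $M\times\R$. It is therefore the sum of the linking numbers between the small disks in one and the small disks in the other. So some such pair of small disks bounds a Hopf pair. This shows that $\iota^{-1}(\Lambda')\subset\Lambda$. Hence $\Theta z$ is good if $z$ is.

\medskip
Finally, a smoothing $\sigma'$ for $\B'$ is a pair $(\sigma,\theta)$ with $s(\sigma)=s(\theta)$, and $R_{\sigma'}=R_\sigma\cup R_\theta$. By \eqref{weight} and \eqref{Theta},
\[
w_\sigma(\Theta z)=\sum_{\sigma'=(\sigma,\theta)}w_{\sigma'}(z).
\]
If $z$ is good and $w_{\sigma'}(z)\neq0$, then $g(\partial\Omega_{\sigma'})\leq g$ by Step 2. Lemma \ref{disks}, applied in the large balls, gives a path from $\Omega_{\sigma'}$ to $\Omega_\sigma$ supported in $U$. Thus $[\Omega_{\sigma'}]_\rho=[\Omega_\sigma]_\rho$. Summing over $\sigma'$ completes Step 4.

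\subsection{Completion of Step 7: Crossing a critical level}\label{s7}
Let $x\in\Sigma_{t_0}$ be the critical point. Choose a sufficient set $V$ for the restriction of $f$ to $\Sigma_{t_0}\setminus\{x\}$. If $x$ has index $1$ or $2$, then by (G1) $K_{t_0}$ is an embedded quadratic cone near $f(x)$. In that case add to $V$ a point close to $f(x)$ on each half of the cone.

Let $\rho$ be a collapse of a neighborhood $U$ of $Z_{t_0}\cup V\cup\{f(x)\}$. Inside $U$ choose small balls $\B$ about the points of $V$, and a ball $B_0$ about $f(x)$ that is disjoint from them. As $t$ passes $t_0$, $K_t$ undergoes one embedded Morse move in $B_0$. Outside $B_0$ and the balls of $\B$ it changes by an isotopy. Let $t_-$ and $t_+$ be regular times close to $t_0$, on opposite sides of it.

Suppose first that $B_0$ contains a neck at time $t_+$ and two disks at time $t_-$. Then $\B$ is a system at both times, with the same diagram. The two added points give circles $a$ and $b$ of $L$, with indices $i$ and $j$. At time $t_+$ they lie in the face that contains the neck, so $\kappa_0(a)=\kappa_0(b)$. Moreover
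\[
Q_-=Q_+-2,\qquad G_+=G_-\cap\{x_i=x_j\}.
\]
If $z_+$ is good at time $t_+$, then by \eqref{X} the cycle $z_-=(1+X_a+X_b)z_+$ is good at time $t_-$. The colorings of $R_\sigma$ at time $t_+$ are those at time $t_-$ for which $\kappa(a)=\kappa(b)$. So $z_+$ and $z_-$ give the same weights.

Suppose next that $B_0$ contains a sphere at time $t_+$ and nothing at time $t_-$. Then $\B$ is a system at time $t_-$. At time $t_+$ add a ball in $B_0$ that meets the sphere in a disk, with boundary $a$. Now $Q_+=Q_--1$. If $z_-$ is good, then so is $z_+=z_-\otimes(1+\kappa_0(a)+X_a)$, and again the weights agree.

In both cases, consider a smoothing $\sigma$ of nonzero weight. By Step 2 the two regions $\Omega_\sigma$ have boundary of genus at most $g$. They differ by an isotopy and the Morse move in $B_0$. By Lemma \ref{collapse}(2) they have the same class, so $\Phi(t_-)=\Phi(t_+)$. This completes the proof of Proposition \ref{key}. \qed

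\section{Proof of Theorems \ref{main}, \ref{width} and \ref{heegaard}}\label{last}
We first explain how Theorem \ref{SS} follows from the published statements. Let $\{S_t\}_{t\in[0,1]}$ be continuous in area and in the Hausdorff topology. Assume that outside finitely many times it is a smooth family of closed orientable embedded surfaces of genus at most $g$. Assume that at those times it is smooth outside finitely many points. Let $m_0$ be the infimum of $\max_t\Area(\psi_t(S_t))$ over smooth families $\psi_t\in\mathrm{Diff}_0(M)$. If $m_0>0$, then $m_0=\sum n_i\Area(\Gamma_i)$ for disjoint embedded minimal surfaces $\Gamma_i$ (\cite{cd}, \cite{dp}), and \eqref{gb} holds (Theorem 1.2 in \cite{k} and the discussion after it).

An embedded sweepout gives a path of regions from $\emptyset$ to $M$. Keep only the part between the last visit to $\emptyset$ and the next visit to $M$. The boundaries are then nonempty, and they tend to points at the two ends. Hausdorff continuity can fail only at an intermediate birth or death. Instead of letting a tiny sphere die, move it next to another component, attach it by a neck and absorb it by an isotopy. Treat births in the reverse way. This preserves the bounds on genus and area. All the families $\psi_t(S_t)$ are embedded sweepouts, so $m_0\geq W_g(M)$. Finally $W_g(M)>0$ by the isoperimetric inequality, because some slice bisects the volume.

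\begin{proof}[Proof of Theorem \ref{main}]
For $t<\min u$ we have $\Omega_t=\emptyset$. For $t>\max u$ we have $\Omega_t=M$, because the degree is odd. Proposition \ref{key} gives $[\emptyset]=[M]$. So there is a path $\{\Omega^\lambda\}$ from $\emptyset$ to $M$ with boundary of genus at most $g$ and area less than $A$. Parameterize it to be stationary where its pieces are joined. Then $\bigcup_\lambda\partial\Omega^\lambda\times\{\lambda\}$ is a closed hypersurface in $M\times\R$ on which $\lambda$ is a Morse function. Its projection to $M$ has degree $\pm1$. This is the required embedded sweepout, and Theorem \ref{SS} supplies the minimal surfaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
Taking $h=0$ shows that $W_g(M\times\R)\leq W_g(M)$. Conversely, suppose that a sweepout has genus at most $g$, that $(f,h,u)$ is an embedding, and that $\max_t\Area(F_t)<A$. These conditions are open, so we may assume that $(f,h)$ is generic. Then $\nu(t)=0$ and $\Area(f_t)\leq\Area(F_t)<A$. By Theorem \ref{main}, $W_g(M)<A$.
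\end{proof}

\begin{proof}[Proof of Theorem \ref{heegaard}]
The manifold $N$ is orientable, and its projection to $M$ has degree $\pm1$. A minimal Heegaard splitting of $N$ gives a Morse function whose levels have genus at most $g(N)$. So $W_{g(N)}(M\times\R)$ is finite for any metric on $M$. By Theorem \ref{width}, $M$ has an embedded sweepout of genus at most $g(N)$. Now apply Lemma \ref{app}.
\end{proof}

\section{Appendix A}
The following lemma is a form of the weak reduction argument of Casson-Gordon \cite{cg}. We include a proof because our sweepouts need not be monotone. We use this result from \cite{cg}: if a Heegaard surface of a compact $3$-manifold compresses to both sides, and any two compressing disks on opposite sides meet, then the boundary of the manifold is incompressible.

\begin{lemma}\label{app}
If $M$ is irreducible and non-Haken and has an embedded sweepout of genus at most $g$, then $g(M)\leq g$.
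\end{lemma}
\begin{proof}
Suppose $g(M)>g$. Then $M\neq\mathbb{S}^3$, so every embedded sphere bounds exactly one ball. For each closed connected orientable surface $S\subset M$ of genus at most $g$ we will choose a region $b(S)$ with boundary $S$, invariantly under isotopy. We treat regions as chains modulo $2$, and extend $b$ additively to disconnected surfaces. For a disk $D$ with $D\cap S=\partial D$, let $S_D$ be the result of pinching $S$ along $D$, and let $\hat D$ be the thickened disk. We require:
\begin{enumerate}
\item[(i)] if $S$ lies in a ball, then $b(S)$ lies in that ball;
\item[(ii)] $b(S)=b(S_D)+\hat D$ for every such disk $D$.
\end{enumerate}

For a sphere $S$, let $b(S)$ be the ball that it bounds. Then (i) holds. By irreducibility $S\cup D$ lies in a ball, so (ii) follows from (i).

Now let $S$ have positive genus, and assume that $b$ is defined in lower genus. Since $M$ is non-Haken, $S$ has a compressing disk $D$. Put $b_D=b(S_D)+\hat D$. If $D$ and $D'$ are disjoint compressing disks, then $b_D=b_{D'}$, as one sees by pinching along both and using (ii) in lower genus. Two compressing disks on the same side of $S$ are joined by a sequence of compressing disks in which consecutive ones are disjoint, by surgery along innermost circles and outermost arcs. So $b_D$ is independent of $D$, except possibly when $S$ compresses to both sides and any two disks on opposite sides meet.

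In that case, thicken $S$ and attach $2$-handles along compressing disks on each side for as long as possible. Call the result $X$. Its boundary components of positive genus are incompressible in $X$ by the result of Casson-Gordon, and they are incompressible outside $X$ by construction. As $M$ is non-Haken, $\partial X$ consists of spheres. If all of them bounded balls outside $X$, then $S$ would be a Heegaard surface of $M$ of genus at most $g$. So $X$ lies in a ball. By (i) in lower genus, $b_D$ lies in this ball for every compressing disk $D\subset X$. There are such disks on both sides of $S$, so again $b_D$ is independent of $D$.

Set $b(S)=b_D$. Property (i) holds because a surface of positive genus in a ball compresses inside the ball. Property (ii) holds by definition when $\partial D$ is essential. When it is inessential, choose a compressing disk disjoint from $D$ and pinch along both. This completes the induction.

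Along an embedded sweepout of genus at most $g$, the chain $\Omega_t+b(\partial\Omega_t)$ has no boundary, so it is $0$ or $M$. It is unchanged by isotopies, and by (i) and (ii) it is unchanged by Morse moves. But it is $0$ at the start and $M$ at the end, a contradiction.
\end{proof}

\begin{thebibliography}{CCKK}
\bibitem[AF]{af} M. Asaeda and C. Frohman. \emph{A note on the Bar-Natan skein module}. Internat. J. Math. 18 (2007) 1225--1243.
\bibitem[BN]{bn} D. Bar-Natan. \emph{Khovanov's homology for tangles and cobordisms}. Geom. Topol. 9 (2005) 1443--1499.
\bibitem[CCKK]{cckk} S. Carter, B. Cooper, M. Khovanov and V. Krushkal. \emph{An extension of Khovanov homology to immersed surface cobordisms}. arXiv:2510.14760.
\bibitem[CG]{cg} A.J. Casson and C.McA. Gordon. \emph{Reducing Heegaard splittings}. Topology Appl. 27 (1987) 275--283.
\bibitem[CL]{cl} G.R. Chambers and Y. Liokumovich. \emph{Converting homotopies to isotopies and dividing homotopies in half in an effective way}. Geom. Funct. Anal. 24 (2014) 1080--1100.
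\bibitem[CD]{cd} T.H. Colding and C. De Lellis. \emph{The min-max construction of minimal surfaces}. Surv. Differ. Geom. VIII (2003) 75--107.
\bibitem[CM]{cm} T.H. Colding and W.P. Minicozzi II. \emph{Width and finite extinction time of Ricci flow}. Geom. Topol. 12 (2008) 2537--2586.
\bibitem[DP]{dp} C. De Lellis and F. Pellandini. \emph{Genus bounds for minimal surfaces arising from min-max constructions}. J. Reine Angew. Math. 644 (2010) 47--99.
\bibitem[FHS]{fhs} M. Freedman, J. Hass and P. Scott. \emph{Least area incompressible surfaces in 3-manifolds}. Invent. Math. 71 (1983) 609--642.
\bibitem[G]{go} V.V. Goryunov. \emph{Local invariants of mappings of surfaces into three-space}. In The Arnold-Gelfand Mathematical Seminars, Birkh\"auser, 1997, 223--255.
\bibitem[ISST]{isst} H. Imori, T. Sano, K. Sato and M. Taniguchi. \emph{Cobordism maps in Khovanov homology and singular instanton homology II}. arXiv:2510.09399.
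\bibitem[Ke]{k} D. Ketover. \emph{Genus bounds for min-max minimal surfaces}. J. Differential Geom. 112 (2019) 555--590.
\bibitem[Kh]{kh} M. Khovanov. \emph{A categorification of the Jones polynomial}. Duke Math. J. 101 (2000) 359--426.
\bibitem[Le]{lee} E.S. Lee. \emph{An endomorphism of the Khovanov invariant}. Adv. Math. 197 (2005) 554--586.
\bibitem[Li]{li} T. Li. \emph{Heegaard genus, degree-one maps, and amalgamation of 3-manifolds}. J. Topol. 15 (2022) 1540--1579.
\bibitem[MY]{my} W.H. Meeks III and S.-T. Yau. \emph{Topology of three dimensional manifolds and the embedding problems in minimal surface theory}. Ann. of Math. 112 (1980) 441--484.
\bibitem[MWW]{mww} S. Morrison, K. Walker and P. Wedrich. \emph{Invariants of 4-manifolds from Khovanov-Rozansky link homology}. Geom. Topol. 26 (2022) 3367--3420.
\bibitem[Ra]{ra} J. Rasmussen. \emph{Khovanov homology and the slice genus}. Invent. Math. 182 (2010) 419--447.
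\bibitem[Ri]{ri} T. Rivi\`ere. \emph{A viscosity method in the min-max theory of minimal surfaces}. Publ. Math. IH\'ES 126 (2017) 177--246.
\bibitem[Ro]{ro} D. Roseman. \emph{Reidemeister-type moves for surfaces in four-dimensional space}. Banach Center Publ. 42 (1998) 347--380.
\bibitem[SS]{ss} F. Smith. \emph{On the existence of embedded minimal 2-spheres in the 3-sphere, endowed with an arbitrary Riemannian metric}. PhD thesis, supervised by L. Simon, University of Melbourne, 1982.
\bibitem[T]{t} P. Turner. \emph{Calculating Bar-Natan's characteristic two Khovanov homology}. J. Knot Theory Ramifications 15 (2006) 1335--1356.
\bibitem[Z]{z} X. Zhou. \emph{On the existence of min-max minimal surface of genus $g\geq2$}. Commun. Contemp. Math. 19 (2017) 1750041.
\end{thebibliography}
\end{document}
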